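\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\on}{\mathbin{\llcorner}}

\title{A Hurewicz theorem for metric spaces and metric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that isoperimetric inequalities for integral currents control the extension of H\"older maps in all dimensions. Suppose that a complete metric space is Lipschitz $1$-connected and satisfies Euclidean isoperimetric inequalities up to dimension $k$. Then it is H\"older $k$-connected for every exponent less than one. No assumption on dimension or compactness is needed, and a discrete form of the hypotheses characterizes the conclusion. We deduce a higher dimensional version of Papasoglu's theorem on asymptotic cones and the optimal extension exponent of the higher Heisenberg groups. For Ahlfors regular, linearly locally contractible manifolds, we show that disks are the only obstruction to H\"older contractibility.
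\end{abstract}

\maketitle

\section{Introduction}

Integral currents go back to Federer and Fleming \cite{FF} and were developed in complete metric spaces by Ambrosio and Kirchheim \cite{AK}. They give rise to a homology theory built from measures, and a basic problem is to understand how much topology this theory controls. It agrees with singular homology, and with its Lipschitz version, if small balls can be contracted by Lipschitz maps with scale-invariant bounds \cite{Mit,RS}. Marti \cite{Mar} recently showed that in degree one, and for quasiconvex spaces homeomorphic to a manifold, an isoperimetric inequality can take the place of such contractions.

An isoperimetric inequality looks much weaker than a contraction. It bounds the mass of a filling, but says nothing about its topology or about the possibility of parametrizing it. In this article we prove that isoperimetric inequalities nevertheless produce contractions, in every dimension and with an arbitrarily small loss of regularity. As in the theorem of Hurewicz, the additional hypothesis concerns only paths and loops. A map $g$ is $(L,\alpha)$-H\"older if $d(g(p),g(q))\le L\,d(p,q)^\alpha$ for all $p,q$.

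\begin{definition}
Let $0<\alpha\le1$. A metric space $X$ is $\alpha$-H\"older $k$-connected if there is $C>0$ such that, for $0\le j\le k$, every $(L,\alpha)$-H\"older map $\mathbb S^j\to X$ has a $(CL,\alpha)$-H\"older extension to the ball. It is locally $\alpha$-H\"older $k$-connected if this holds for all sufficiently small $L$.
\end{definition}

The case $\alpha=1$ is Lipschitz $k$-connectedness, the standard hypothesis in Lipschitz extension theorems \cite{LS}. Basso, Wenger and Young \cite{BWY} proved that it implies Euclidean isoperimetric inequalities up to dimension $k$ in spaces of finite Nagata dimension. The closest result in the opposite direction concerns $k=1$. Lytchak, Wenger and Young \cite{LWY} proved that a complete, locally compact, geodesic space with a quadratic isoperimetric inequality for Lipschitz curves is $\alpha$-H\"older $1$-connected for all $\alpha<1$. Our main theorem treats all higher dimensions.

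\begin{theorem}\label{thm:main}
Let $X$ be a complete quasiconvex metric space that satisfies Euclidean isoperimetric inequalities for integral currents in dimensions $1,\dots,k$. If $X$ is $\alpha$-H\"older $1$-connected, then it is $\beta$-H\"older $k$-connected for every $\beta<\alpha$. If the inequalities hold for small mass and $X$ is locally $\alpha$-H\"older $1$-connected, then the conclusion holds locally.
\end{theorem}

The isoperimetric inequalities are defined in Section \ref{sec:isop}. The space need not be locally compact, doubling or finite dimensional. We do not reach the endpoint $\beta=\alpha$. In particular, we do not prove that a Lipschitz $1$-connected space with these inequalities is Lipschitz $k$-connected. Combining the theorem with \cite{LWY} gives a statement whose quantitative hypotheses are purely isoperimetric.

\begin{corollary}\label{cor:cones}
Let $X$ be a complete, locally compact, geodesic metric space. Suppose that $X$ satisfies a quadratic isoperimetric inequality for Lipschitz curves and Euclidean isoperimetric inequalities for integral currents in dimensions $1,\dots,k$. Then $X$ and all its asymptotic cones are $k$-connected, and they are $\beta$-H\"older $k$-connected for every $\beta<1$.
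\end{corollary}

For $k=1$, the simple connectedness of the cones is the theorem of Papasoglu \cite{Pap}. Riley \cite{Ril} characterized the higher connectedness of asymptotic cones by subdivision properties. The corollary shows that bounds on volume suffice.

The proof of Theorem \ref{thm:main} only uses fillings of discrete cycles, whose simplices are finite subsets of $X$. The notion of a filling exponent, given in Definition \ref{def:exp}, measures how many simplices such a filling needs. In these terms the theorem has a converse.

\begin{theorem}\label{thm:iff}
For a complete metric space $X$ and $k\ge1$, the following are equivalent.
\begin{enumerate}
\item $X$ is $\beta$-H\"older $k$-connected for every $\beta<1$.
\item $X$ is $\beta$-H\"older $1$-connected for every $\beta<1$ and, for $2\le j\le k+1$, every $\nu>j/(j-1)$ is a filling exponent of $X$ in degree $j$.
\end{enumerate}
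\end{theorem}

We now return to metric manifolds. Ahlfors $2$-regular, linearly locally contractible surfaces satisfy a local quadratic isoperimetric inequality, and this is the key to their homology in \cite{Mar}. In higher dimensions such manifolds can fail to have good parametrizations \cite{HW,PW,Sem2}, and the arguments in these papers rest on the way disks meet certain solid tori. For H\"older contractibility, we show that there is no obstruction beyond disks.

\begin{theorem}\label{thm:mfd}
Let $X$ be a metric space homeomorphic to a closed, oriented, connected smooth $n$-manifold $M$. Suppose that $X$ is Ahlfors $n$-regular, linearly locally contractible and locally $\alpha$-H\"older $1$-connected. Then $X$ is locally $\beta$-H\"older $k$-connected for all $k$ and all $\beta<\alpha$. In particular, every homeomorphism $M\to X$ is a uniform limit of $\beta$-H\"older maps, and $\beta$-H\"older singular chains compute the singular homology of $X$. If $X$ satisfies a quadratic isoperimetric inequality for Lipschitz curves, then this holds for every $\beta<1$.
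\end{theorem}

The approximating maps have degree $\pm1$, but need not be injective. In Section \ref{sec:ex} we show that the hypothesis on loops cannot be dropped in any dimension $n\ge3$. We also show there that the Heisenberg group $\mathbb H^n$, $n\ge2$, is $\beta$-H\"older $k$-connected for all $k$ and all $\beta<\frac{n+1}{n+2}$. This bound is optimal. The corresponding extension theorem for $\mathbb H^1$ is due to Wenger and Young \cite{WY2}.

\medskip

We describe the organization of the article and the main ideas. Section \ref{sec:pre} contains the definitions and some elementary tools. In Section \ref{sec:hol} we pass from discrete fillings to H\"older maps. Suppose that the subdivided boundary of a $j$-simplex bounds a chain of $N$ much smaller simplices. We cut $N$ holes of size about $N^{-1/j}$ into the simplex and map them onto the small simplices. If $j\ge3$, the classical Hurewicz theorem extends this map over the rest, with values in the $(j-1)$-skeleton. The extension may have an enormous Lipschitz constant. However, when the construction is iterated, a point pays this constant only when it drops to a lower skeleton, and so at most $j$ times. The H\"older exponent therefore depends only on the number of holes. In Section \ref{sec:cur} we turn fillings by currents into discrete fillings, with a logarithmic loss, and prove Theorem \ref{thm:main}. In Section \ref{sec:mfd} we construct discrete fillings in manifolds by Poincar\'e duality.

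Several ingredients are borrowed. The conversion of homological fillings into homotopical ones of nearly the same volume goes back to Gromov \cite{Gro} and White \cite{Whi}; see also \cite{VW} for recent work on filling Lipschitz spheres. Self-similar maps with holes appear in \cite{Kau,WY2}, and related multiscale estimates in \cite{BGM}. We use the region growing argument of Leighton and Rao \cite{LR}, random partitions as in \cite{Bar}, and Young's method of filling a cycle through a sequence of approximations \cite{You1}. The use of duality in Section \ref{sec:mfd} is in the spirit of Semmes \cite{Sem1}.

\section{Preliminaries}\label{sec:pre}

The letter $C$ denotes constants that depend only on the data in the statement at hand. It may change from line to line.

\subsection{Metric notions}
A metric space $X$ is quasiconvex if any two points $x,y$ are joined by a curve of length at most $Cd(x,y)$. It is Ahlfors $n$-regular if $\mathcal H^n(B(x,r))$ is comparable to $r^n$ for $r\le\diam X$. It is linearly locally contractible if every sufficiently small ball $B(x,r)$ is contractible in $B(x,Cr)$.

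Let $K$ be the simplicial complex whose simplices are all finite non-empty subsets of $X$. We realize each simplex as a regular Euclidean simplex with unit edges. By $\diam\sigma$ we always mean the diameter in $X$ of the vertex set of $\sigma$. We write $K^{(j)}$ for the $j$-skeleton and $K(F)$ for the simplex spanned by a finite set $F\subset X$.

A \emph{system of $\beta$-H\"older simplices} of dimension $d$ is a map $f\colon K^{(d)}\to X$ that fixes the vertices and is $(C\diam\sigma,\beta)$-H\"older on each simplex $\sigma$. A local system is only defined on the simplices whose diameter is below some threshold.

\begin{lemma}\label{lem:system}
A metric space $X$ is (locally) $\beta$-H\"older $k$-connected if and only if it has a (local) system of $\beta$-H\"older simplices of dimension $k+1$. In this case the following hold.
\begin{enumerate}
\item Continuous maps from compact polyhedra of dimension at most $k+1$ to $X$ are uniform limits of $\beta$-H\"older maps.
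\item The inclusion of $\beta$-H\"older singular chains into all singular chains induces isomorphisms on homology in degrees at most $k$.
\item In the global case, $X$ and its asymptotic cones are $k$-connected and $\beta$-H\"older $k$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the extension property, we obtain a system by extending over one skeleton at a time. Conversely, let $f$ be a system, let $j\le k$, and let $g$ be an $(L,\beta)$-H\"older map on the boundary of $[0,1]^{j+1}$. Take a Whitney triangulation of the open cube, in which each simplex is uniformly bi-Lipschitz to a regular simplex of size comparable to its distance from the boundary. For a point $p$, let $p^*$ be a nearest boundary point. Send each vertex $p$ to $g(p^*)$, extend simplicially to a map into $K$, and compose with $f$. The resulting map $G$ is $(CL,\beta)$-H\"older on every simplex, and $d(G(p),g(p^*))\le CL|p-p^*|^\beta$. If $|p-q|\le|p-p^*|/2$, then the segment from $p$ to $q$ meets boundedly many simplices. All other pairs can be compared through $p^*$ and $q^*$. Hence $G$ is a $(CL,\beta)$-H\"older extension of $g$. If $g$ is merely continuous, the same recipe gives a continuous extension whose image has comparable diameter.

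For (1), apply the recipe to a fine triangulation of the polyhedron. For (2), straighten a small singular simplex by composing $f$ with the affine map into $K$ determined by its vertices. After barycentric subdivision, the simplices of a given chain have small diameter, and small H\"older constant if they are H\"older. By induction over faces, those of dimension at most $k$ are compatibly homotopic to their straightenings, through H\"older homotopies if they are H\"older. Straightening cycles gives surjectivity, and straightening their fillings gives injectivity. For (3), choose a representing sequence for each point of the cone. The ultralimits of the corresponding H\"older simplices form a system in the cone.
\end{proof}

\subsection{Discrete chains}
Let $C_j(X)$ be the group of oriented simplicial $j$-chains of $K$ with integer coefficients. A simplex with a repeated vertex is zero. We write $|c|$ for the sum of the absolute values of the coefficients of $c$. The mesh of $c$ is the largest diameter of its simplices, and $C_j^r$ is the group of chains of mesh at most $r$. In degree zero, cycles are understood to be reduced, and chain maps preserve the augmentation. A map $\pi$ of vertices induces a chain map $\pi_\#$. The cone $p*c$ over $c$ with apex $p$ satisfies $\partial(p*c)=c$ if $c$ is a cycle.

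\begin{definition}\label{def:exp}
Let $j\ge2$. A number $\nu\ge1$ is a filling exponent of $X$ in degree $j$ if there is $C>0$ such that, for all $r>0$, every cycle $z\in C^r_{j-1}$ bounds a chain $c\in C_j^{Cr}$ with $|c|\le C|z|^\nu$. It is a local filling exponent if this holds whenever $r\le r_0(|z|)$, for some positive function $r_0$.
\end{definition}

\begin{lemma}\label{lem:cone}
Let $\Sigma$ be a simplicial complex of dimension at most $d$ and let $\phi,\psi\colon C_*(\Sigma)\to C_*(X)$ be chain maps. There is a chain homotopy $h$ between them such that $h\tau$ only uses vertices that occur in $\phi\tau'$ or $\psi\tau'$ for faces $\tau'\subset\tau$, and
$$|h\tau|\le C_d\sum_{\tau'\subset\tau}\big(|\phi\tau'|+|\psi\tau'|\big).$$
\end{lemma}

\begin{proof}
Define inductively $h\tau=p_\tau*(\phi\tau-\psi\tau-h\partial\tau)$, where $p_\tau$ is one of these vertices.
\end{proof}

\begin{lemma}\label{lem:round}
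Let $r,s>0$.
\begin{enumerate}
\item If $z\in C_j^r$ is non-zero, then there is a map $\pi$ that moves its vertices by at most $s$ and satisfies $|\pi_\#z|\le C_j\big(r\log(2|z|)/s\big)^j|z|$.
\item If $X$ is compact and doubling, then there is a random map $\pi\colon X\to X$ that moves points by at most $2s$, such that $\pi_\#\sigma\ne0$ has probability at most $C(r/s)^j$ for every $j$-simplex $\sigma$ with $\diam\sigma\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases we take points $p_1,\dots,p_J$ and independent radii $t_1,\dots,t_J$, and we let $\pi(x)$ be the first $p_i$ with $d(x,p_i)\le t_i$. If $\pi_\#\sigma\neq0$, then $j$ of the balls each capture some, but not all, of the vertices of $\sigma$ that are still unassigned.

For (1), let the $p_i$ be the vertices of $z$ and let the $t_i$ be exponentially distributed with rate $\theta=\log(4J)/s$. With probability at least $3/4$, all radii are at most $s$. Given that a ball captures an unassigned vertex of $\sigma$, it misses another one with probability at most $\theta r$, since the distribution has no memory. So the expectation of $|\pi_\#z|$ is at most $(\theta r)^j|z|$, and Markov's inequality gives the claim.

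For (2), we may assume $r\le s$. Let the $p_i$ form a maximal $s$-separated set and let the $t_i$ be uniform in $[s,2s]$. Boundedly many balls can meet $\sigma$, and each separates its vertices with probability at most $r/s$, independently of the others.
\end{proof}

\subsection{Isoperimetric inequalities}\label{sec:isop}
Let $X$ be complete. We denote by $\bI_j(X)$ the group of integral $j$-currents, and by $\|T\|$ and $\bM(T)$ the mass measure and the mass of $T$; see \cite{AK}. The group $\bI_0(X)$ equals $C_0(X)$. We use the slicing theorem \cite[Theorems 5.6 and 5.7]{AK} in the following form. If $T\in\bI_j(X)$, $j\ge1$, and $B_t$ is the closed ball of radius $t$ about a fixed point, then for almost every $t$ the current $T\on B_t$ is integral and
\begin{equation}\label{eq:slice}
\bM\big(\partial(T\on B_t)-(\partial T)\on B_t\big)\le\frac{d}{dt}\|T\|(B_t).
\end{equation}

We say that $X$ satisfies a Euclidean isoperimetric inequality in dimension $q\ge1$ if every cycle $Z\in\bI_q(X)$ bounds some $T\in\bI_{q+1}(X)$ with $\bM(T)\le C\bM(Z)^{(q+1)/q}$. The small mass inequality requires this only for $\bM(Z)<m_0$, where $m_0>0$. A quadratic isoperimetric inequality for Lipschitz curves means that every Lipschitz loop of length $\ell$ is the trace of a Sobolev disk of area at most $C\ell^2$; see \cite{LWY,Mar}. The next lemma is well known \cite{AK,Wen}. We include the proof to cover the small mass case.

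\begin{lemma}\label{lem:density}
Suppose that $X$ satisfies the (small mass) inequality in dimension $j-1\ge1$. Then every cycle $Z\in\bI_{j-1}(X)$ (with $\bM(Z)<m_0$) has a filling $T$ such that $\bM(T)\le C\bM(Z)^{j/(j-1)}$ and $\|T\|(B(x,t))\ge t^j/C$ whenever $x\in\spt T$ and $t\le d(x,\spt Z)$.
\end{lemma}

\begin{proof}
The fillings of $Z$ form a complete metric space with respect to mass. By Ekeland's principle there is a filling $T$ with the required mass bound such that $\bM(T)\le\bM(T')+\frac12\bM(T-T')$ for every other filling $T'$. Let $V(t)=\|T\|(B_t)$, where $B_t$ is centered at $x$. Replacing $T\on B_t$ by an isoperimetric filling of its boundary and using \eqref{eq:slice}, we obtain $V(t)\le CV'(t)^{j/(j-1)}$ for almost every $t<d(x,\spt Z)$ with $V'(t)<m_0$. For $V'(t)\ge m_0$ this inequality follows from the bound on $\bM(T)$. Integration completes the proof.
\end{proof}

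\section{H\"older connectedness}\label{sec:hol}

The following proposition is the core of the article.

\begin{proposition}\label{prop:hur}
Let $X$ be complete and $\alpha$-H\"older $1$-connected, and let $\nu_j$ be a filling exponent in degree $j$ for $3\le j\le k+1$. Put $\delta_1=1$, $\delta_2=2$ and $\delta_j=\nu_j\delta_{j-1}$. Then $X$ is $\beta$-H\"older $k$-connected whenever
$$0<\beta<\alpha\min_{1\le j\le k+1}\frac{j}{\delta_j}.$$
If the hypotheses hold locally, then so does the conclusion.
\end{proposition}

We first construct a self-map of $K^{(k+1)}$, which we then iterate.

\begin{lemma}\label{lem:holes}
Under the global hypotheses of Proposition \ref{prop:hur}, there are $\varepsilon\in(0,1)$, $L\ge1$ and a map $\phi\colon K^{(k+1)}\to K^{(k+1)}$ that fixes the vertices and has the following properties on each simplex $\sigma$ of dimension $j\ge1$. Here $\rho=\varepsilon^{1/\beta}$.
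\begin{itemize}
\item[(a)] The restriction $\phi|_\sigma$ is an $L$-Lipschitz map into $K(F_\sigma)$. The set $F_\sigma$ contains the vertices of $\sigma$, has at most $L$ elements, and has diameter at most $L\diam\sigma$.
\item[(b)] The simplex $\sigma$ contains a family of copies of itself scaled by $\rho$, called holes, at distance at least $1/L$ from each other and from $\partial\sigma$. Each hole is mapped by a similarity onto a $j$-simplex of diameter at most $\varepsilon\diam\sigma$.
\item[(c)] The closure $P_\sigma$ of the complement of the holes is mapped into $K^{(j-1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m$ be a large integer. We define $\phi$ on one skeleton after the other, in such a way that a $j$-simplex $\sigma$ has at most $A_jm^{\delta_j}$ holes, whose images have diameter at most $A_jm^{-\alpha}\diam\sigma$. The constants $A_j$ will be determined by the constants in the hypotheses and will not depend on $m$. We may therefore put $\varepsilon=m^{-\alpha}\max_jA_j$ at the outset. For small $\rho$, the interior of a regular $j$-simplex contains at least $\rho^{-j}/C$ disjoint copies scaled by $\rho$. Now $\rho^{-j}$ is a constant multiple of $m^{j\alpha/\beta}$, and $j\alpha/\beta>\delta_j$. Hence we can fix $m$ so large that $\varepsilon<1$ and there is room for the required number of holes in each dimension. We fix positions for them.

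\emph{Dimensions one and two.} Let $g$ be a system of $\alpha$-H\"older simplices of dimension $2$. Cut every edge into $m$ equal segments and every triangle into $m^2$ equal triangles. Let $g_m$ be the simplicial map into $K$ that agrees with $g$ on the new vertices, and let $F_\sigma$ consist of the images of the new vertices in $\sigma$. The small simplices in $\sigma$ have images of diameter at most $Cm^{-\alpha}\diam\sigma$.

On an edge, let $\phi$ run through the same edge path as $g_m$, crossing one edge of $K$ on each hole and resting at a vertex in between. Now let $\sigma$ be a triangle. In each small triangle on which $g_m$ is injective, expand a concentric triangle onto the whole and push the remaining annulus to the boundary. This changes $g_m$ into a map that sends at most $m^2$ disjoint triangles affinely onto $2$-simplices, and the rest into $K(F_\sigma)^{(1)}$. Its boundary values differ from $\phi|_{\partial\sigma}$ by a homotopy in $K(F_\sigma)^{(1)}$, which we insert in a collar. Finally, a homeomorphism of $\sigma$ that fixes the boundary moves the triangles to the prescribed holes.

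\emph{Dimension $j\ge3$.} By (b) and (c), the cellular chain $z=\phi_*(\partial\sigma)$ is the sum of the oriented images of the holes in the faces of $\sigma$. So it is a cycle with $|z|\le(j+1)A_{j-1}m^{\delta_{j-1}}$ and mesh at most $A_{j-1}m^{-\alpha}\diam\sigma$. By hypothesis,
$$z=\partial(\tau_1+\dots+\tau_N),\qquad N\le A_jm^{\delta_j},\qquad\diam\tau_i\le A_jm^{-\alpha}\diam\sigma,$$
for oriented $j$-simplices $\tau_i$. The connected components of $\bigcup\tau_i$ that do not meet $z$ carry cycles, and we discard them. Let $F_\sigma$ consist of the vertices of the remaining $\tau_i$ and of the sets $F_{\sigma'}$ for the proper faces $\sigma'$ of $\sigma$. Its cardinality and the ratio $\diam F_\sigma/\diam\sigma$ are bounded independently of $\sigma$.

Map the $i$th hole onto $\tau_i$ by an orientation preserving similarity. This defines $\phi$ on $\partial P_\sigma$, with values in $Y=K(F_\sigma)^{(j-1)}$. The complex $Y$ is $(j-2)$-connected and $j-2\ge1$. Thus the only obstruction to an extension $P_\sigma\to Y$ lies in $\pi_{j-1}(Y)$, which equals $H_{j-1}(Y)$ by the Hurewicz theorem. The obstruction is the class of $z-\sum\partial\tau_i=0$, so an extension exists.

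\emph{Uniformity.} In each dimension we have solved an extension problem for a map $\partial P_\sigma\to K(F_\sigma)^{(j-1)}$. By simplicial approximation, it has a piecewise linear solution. Once $F_\sigma$ is enumerated, the problem is determined by the maps on the faces of $\sigma$ and the list of the images of the holes. By induction, only finitely many such problems occur. We choose one piecewise linear solution for each of them and use it whenever the problem occurs. This yields a uniform constant $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hur}]
By Lemma \ref{lem:system}, it suffices to construct a system $f$ of $\beta$-H\"older simplices of dimension $k+1$. We do this by induction over skeleta, with the additional property $f\circ\phi=f$. Suppose that $f$ is defined on $K^{(j-1)}$, and let $p$ be a point of a $j$-simplex $\sigma$.

If some iterate $\phi^l(p)$ lies in $K^{(j-1)}$, we put $f(p)=f(\phi^l(p))$. This does not depend on $l$. Otherwise, $\phi^l(p)$ lies in the interior of a $j$-simplex $\sigma_l$ with $\diam\sigma_l\le\varepsilon^l\diam\sigma$ for every $l$. By (a), the vertices of $\sigma_{l+1}$ are within $L\diam\sigma_l$ of those of $\sigma_l$. So they converge to a point of $X$, which we call $f(p)$. Clearly $f\circ\phi=f$. Summing a geometric series gives
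\begin{equation}\label{eq:diam}
\diam f(\sigma)\le C\diam\sigma .
\end{equation}
It remains to bound, for distinct $p,q\in\sigma$, the quotient
$$R_\sigma(p,q)=\frac{d(f(p),f(q))}{\diam\sigma\cdot|p-q|^\beta}.$$
If $p$ and $q$ lie in a hole with image $\tau$, then $\varepsilon=\rho^\beta$ and (b) imply
\begin{equation}\label{eq:scale}
R_\sigma(p,q)\le R_\tau(\phi(p),\phi(q)).
\end{equation}

By induction, $f$ is $(C\diam\sigma,\beta)$-H\"older on each simplex of $K(F_\sigma)^{(j-1)}$. As $F_\sigma$ has at most $L$ elements, the same is true on the whole complex, with a larger constant. Since $f=f\circ\phi$, properties (a) and (c) bound $R_\sigma(p,q)$ for $p,q\in P_\sigma$. Next, suppose that $p\in\partial\sigma$. Then either $q\in P_\sigma$, or $|p-q|\ge1/L$ and \eqref{eq:diam} applies. So $R_\sigma(p,q)$ is bounded in this case too.

Now suppose that $p$ and $q$ do not lie in a common hole. The segment from $p$ to $q$ contains points $p',q'\in P_\sigma$ such that $p'$ equals $p$ or lies on the boundary of the hole containing $p$, and likewise for $q'$. The first case applies to the pair $(p',q')$. By \eqref{eq:scale}, the second case applies to $(p',p)$ and $(q',q)$. Hence $R_\sigma(p,q)\le C$. Finally, if $p$ and $q$ lie in a common hole, we apply \eqref{eq:scale} repeatedly. Each step multiplies the distance by $1/\rho$, so the points are eventually separated. This completes the induction.

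In the local case we define $\phi$ and $f$ only on the $j$-simplices of diameter at most $r_j$. The numbers $m$ and $L$ do not depend on the $r_j$, and the cycles to be filled have boundedly many simplices. We can therefore choose the $r_j$ so small that the local hypotheses apply and $Lr_j\le r_{j-1}$. Then the domain of $\phi$ is invariant, and the proof is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
If $\nu_j$ is close to $j/(j-1)$ for each $j$, then $\delta_j$ is close to $j$. So (2) implies (1) by Proposition \ref{prop:hur}.

Assume (1). Fix $\beta<1$, a small $\eta>0$, and a system $f$ of $\beta$-H\"older simplices of dimension $k+1$. Order $X$ linearly. Let $S_m\sigma$ be the chain obtained by cutting $\sigma$ into $m^{\dim\sigma}$ simplices, using the edgewise subdivision, and applying $f$ to the vertices. Then $S_m$ is a chain map, $S_1$ is the identity, and $S_m\sigma$ has mesh at most $Cm^{-\beta}\diam\sigma$. The subdivision of order $mm'$ refines that of order $m$.

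Let $z\in C_{j-1}^r$ be a cycle with $N=|z|\ge1$. Put $Q=Q_0N^\eta$ and $m=\lceil Q^{1/\beta}\rceil$. If the constant $Q_0$ is large enough, Lemma \ref{lem:round}(1) gives cycles $z_0=z,z_1,z_2,\dots$ with the following properties. The cycle $z_{i+1}$ arises by moving the vertices of $z_i$ by at most $Q^{i+1}r$, the mesh of $z_i$ is at most $4Q^ir$, and
$$|z_i|\le Q^{-i(j-1)(1-\eta)}N.$$
Thus $z_i\ne0$ only if $Q^{i(j-1)(1-\eta)}\le N$, and this happens for boundedly many $i$. By Lemma \ref{lem:cone}, $z_i-z_{i+1}=\partial c_i$, where $c_i$ has mesh at most $CQ^{i+1}r$ and $|c_i|\le C|z_i|$. Applying that lemma to the subdivision of order $m^i$ gives $S_{m^i}z_i-S_{m^{i+1}}z_i=\partial c_i'$, where $c_i'$ has mesh at most $Cr$ and $|c_i'|\le Cm^{(i+1)(j-1)}|z_i|$. The chain $c=\sum_i(c_i'+S_{m^{i+1}}c_i)$ has boundary $z$ and mesh at most $Cr$. Moreover,
$$|c|\le C\sum_im^{(i+1)j}|z_i|\le CN^{\nu},\qquad\nu=\frac{j}{\beta}\left(\eta+\frac1{(j-1)(1-\eta)}\right).$$
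Since $\nu\to j/(j-1)$ as $\beta\to1$ and $\eta\to0$, this proves (2).
\end{proof}

\section{From currents to discrete fillings}\label{sec:cur}

Without a bound on the dimension of $X$, the deformation theorem of \cite{BWY} is not available. We replace it by the following way of cutting currents.

\begin{lemma}\label{lem:cut}
Let $\cS$ be a finite family of integral $q$-currents, $q\ge1$, whose supports are covered by balls $B(p_1,s),\dots,B(p_J,s)$. Then there are disjoint Borel sets $A_i\subset B(p_i,2s)$ that cover the supports, such that all $S\on A_i$ are integral and
$$\sum_{S\in\cS}\sum_i\bM(\partial(S\on A_i))\le\sum_{S\in\cS}\bM(\partial S)+\frac{4\log(J+1)}{s}\sum_{S\in\cS}\bM(S).$$
\end{lemma}

\begin{proof}
Let $\mu=\sum_S\|S\|$, which we may assume to be non-zero. Suppose that $A_1,\dots,A_{i-1}$ have been chosen and that the restrictions of the currents to the complement $E$ of these sets are integral. Let $B_t$ be the closed ball of radius $t$ about $p_i$, and put $v(t)=\mu(X)/J+\mu(E\cap B_t)$. Since $v(2s)/v(s)\le J+1$, we have $v'(t)\le s^{-1}\log(J+1)v(t)$ for a set of $t\in(s,2s)$ of positive measure. Choose such a $t$ for which \eqref{eq:slice} holds for all the restricted currents, and put $A_i=E\cap B_t$. This cut increases the total boundary mass by at most
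$$2v'(t)\le2s^{-1}\log(J+1)\big(\mu(X)/J+\mu(A_i)\big).$$
Summing over $i$ gives the claim.
\end{proof}

\begin{proposition}\label{prop:disc}
Let $X$ be complete and quasiconvex, let $j\ge2$, and suppose that $X$ satisfies Euclidean isoperimetric inequalities in dimensions $1,\dots,j-1$. Then every cycle $z\in C_{j-1}^r$ with $N=|z|\ge1$ bounds a chain $c\in C_j^{Cr}$ with
$$|c|\le CN^{j/(j-1)}\log^j(2N).$$
Under small mass inequalities, this holds for $r\le r_0(N)$.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the list of all faces of the simplices of $z$, including these simplices themselves, repeated according to multiplicity. It has at most $CN$ entries. We define a chain map $\Lambda$ from these faces to integral currents. It fixes vertices and sends an edge to a quasiconvex curve joining its endpoints. In higher dimensions, $\Lambda\tau$ is the filling of $\Lambda\partial\tau$ given by Lemma \ref{lem:density}. By induction, $\bM(\Lambda\tau)\le Cr^{\dim\tau}$. The density bound shows that $\spt\Lambda\tau$ lies within distance $Cr$ of the vertices of $\tau$.

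Let $T$ be the filling of $\Lambda z$ given by Lemma \ref{lem:density}. Then $\bM(T)\le CN^{j/(j-1)}r^j$. In the small mass case, all these fillings exist if $r$ is small in terms of $N$. By the density bound, a $2r$-separated set of points of $\spt T$ at distance at least $r$ from $\spt\Lambda z$ has at most $C\bM(T)/r^j$ elements. Hence the supports of $T$ and of all $\Lambda\tau$ are covered by $J\le CN^{j/(j-1)}$ balls $B(p_i,s)$ with $s=Cr$.

We now define finite families $\cS_q$ of integral $q$-currents by descending induction, starting with $\cS_j=\{T\}$. For $q\ge1$, let $A_i^q$ be the sets that Lemma \ref{lem:cut} provides for $\cS_q$. The family $\cS_{q-1}$ consists of all $\partial(S\on A_i^q)$ with $S\in\cS_q$, together with the $\Lambda\tau$ for the $(q-1)$-dimensional entries $\tau$ of $\mathcal F$. Members of the first kind are cycles. So the total boundary mass of $\cS_q$ is at most $CNr^{q-1}$, and the total masses $a_q=\sum_{S\in\cS_q}\bM(S)$ satisfy
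$$a_{q-1}\le CNr^{q-1}+Cr^{-1}\log(2N)\,a_q .$$
It follows that $a_0\le CN^{j/(j-1)}\log^j(2N)$.

Let $G_q$ be the group generated by $\cS_q$. We define homomorphisms $D_q\colon G_q\to C_q(X)$ by letting $D_0$ be the identity and putting
$$D_qS=\sum_ip_i*D_{q-1}\big(\partial(S\on A_i^q)\big).$$
They form a chain map. Indeed, by induction each $D_{q-1}(\partial(S\on A_i^q))$ is a cycle, and so $\partial D_qS=\sum_iD_{q-1}(\partial(S\on A_i^q))=D_{q-1}\partial S$. By another induction, the vertices of $D_qS$ lie within $2qs$ of $\spt S$, its mesh is at most $4qs$, and $\sum_{S\in\cS_q}|D_qS|\le a_0$.

Lemma \ref{lem:cone} gives a chain homotopy $h$ between the identity and $D\Lambda$ on the faces of $z$. The chain $hz$ has mesh at most $Cr$, and $|hz|\le C(N+a_0)$. Since $z-D\Lambda z=\partial hz$ and $D\Lambda z=\partial DT$, the chain $c=DT+hz$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:cones}]
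By Proposition \ref{prop:disc}, every $\nu>j/(j-1)$ is a (local) filling exponent in degree $j$ for $j\le k+1$. The theorem now follows from Proposition \ref{prop:hur}. In the situation of the corollary, $X$ is $\alpha$-H\"older $1$-connected for all $\alpha<1$ by the theorem of \cite{LWY} stated in the introduction. We conclude by Theorem \ref{thm:main} and Lemma \ref{lem:system}(3).
\end{proof}

\section{Metric manifolds}\label{sec:mfd}

In this section $X$ is Ahlfors $n$-regular, linearly locally contractible, and homeomorphic to a closed, oriented, connected Riemannian $n$-manifold $M$. We fix a bound for the dimensions of the chains considered. All scales are assumed to be smaller than a constant depending on $X$ and this bound. Our goal is the following statement.

\begin{proposition}\label{prop:mfd}
For every $j\ge2$, every $\nu>j/(j-1)$ is a local filling exponent of $X$ in degree $j$.
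\end{proposition}

Linear local contractibility gives a chain map $\Theta$ from small discrete chains to singular chains such that $\Theta\tau$ is supported within distance $C\diam\tau$ of $\tau$. In the other direction, let $v$ send a singular simplex to the simplex spanned by its vertices. By Lemma \ref{lem:cone}, $v\Theta$ is chain homotopic to the identity, through a homotopy that increases the mesh, and moves vertices, by at most $C$ times the original mesh. This remains true if an iterated barycentric subdivision is inserted between $\Theta$ and $v$. We call a discrete $n$-cycle \emph{fundamental} if its image under $\Theta$ represents the fundamental class of $X$. Moving the vertices slightly preserves this property.

\begin{lemma}\label{lem:fund}
For every $r$ there is a fundamental cycle $[X]_r\in C_n^r$ such that each ball of radius $r$ meets at most $C$ of its simplices, counted with multiplicity.
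\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{BMW}, $X$ has a metric fundamental class. This is a cycle $T\in\bI_n(X)$ such that $\|T\|\le C\mathcal H^n$ and $\varphi_\#T=\deg(\varphi)\llbracket M\rrbracket$ for all Lipschitz maps $\varphi\colon X\to M$. Take a maximal $r/4$-separated set and let $\Sigma$ be the nerve of the balls of radius $r/2$ about its points, with edge length $r$. The vertices of $\Sigma$ have bounded degree, and a partition of unity gives a $C$-Lipschitz map $\psi\colon X\to\Sigma$. The mass of $\psi_\#T$ in each star is at most $Cr^n$. By the deformation theorem with local mass bounds \cite[Appendix]{BWY}, $\psi_\#T$ is homologous to a simplicial cycle whose coefficient on each simplex is at most $Cr^{-n}$ times the mass of $\psi_\#T$ within distance $Cr$ of that simplex. We let $[X]_r$ be this cycle.

Linear local contractibility gives a continuous map $\theta\colon\Sigma\to X$ that induces the same map on homology as $\Theta$, with $\theta\circ\psi$ homotopic to the identity. Compose $\theta$ with a homeomorphism $X\to M$ of degree one, and let $g$ be a homotopic Lipschitz map. Then $g_\#\psi_\#T=\llbracket M\rrbracket$. Hence $[X]_r$ is fundamental.
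\end{proof}

A $p$-cochain of scale $t$ is a homomorphism $u\colon C_p^t\to\Z$. It is supported in a set $E$ if it vanishes on all simplices that have a vertex outside $E$. It is bounded by $Q$ if $|u(\sigma)|\le Q$ for all simplices $\sigma$. An $n$-cocycle of scale $t$ takes the same value on all fundamental cycles of mesh at most $t/C$. We denote this value by $u[X]$.

\begin{lemma}\label{lem:local}
There is $A\ge1$ such that for every $Q\ge1$ there is $Q'$ with the following properties, for all $x\in X$ and $t\le R\le Qt$.
\begin{enumerate}
\item Every cycle $z$ of mesh at most $t$ in $B(x,R)$ with $|z|\le Q$ bounds a chain $c$ of mesh at most $At$ in $B(x,AR)$ with $|c|\le Q'$.
\item Let $u$ be a $p$-cocycle of scale $t$, supported in $B(x,R)$ and bounded by $Q$. If $p=n$, assume that $u[X]=0$. Then, at scale $t/A$, we have $u=\delta w$ for a cochain $w$ supported in $B(x,AR)$ and bounded by $Q'$. For $p=0$ this means that $u=0$.
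\item There is an $n$-cocycle $u$ of scale $t$, supported in $B(x,At)$ and bounded by $A$, with $u[X]=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first ignore the bounds on the coefficients. For (1), fill $\Theta z$ in $B(x,CR)$, subdivide until all singular simplices have diameter at most $t$, apply $v$, and correct by the homotopy above.

For (2), the cocycle $v^*u$ on small singular simplices defines a class in
$$H^p_c(B(x,2R))\cong H_{n-p}(B(x,2R)),$$
which has augmentation zero if $p=n$. By linear local contractibility and the naturality of Poincar\'e duality, this class vanishes in $H^p_c(B(x,CR))$. So $v^*u=\delta w_0$ on small singular simplices, where $w_0$ has compact support in $B(x,CR)$. We take $w=w_0\circ\Theta+u\circ h$, where $h$ is the homotopy between the identity and $v\Theta$. For (3), pull back by $\Theta$ a cocycle that represents the generator of $H^n(X,X\setminus\{x\})$.

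To obtain the bounds, take a maximal $t/C$-separated set $Z$ and a nearest point map $\pi\colon X\to Z$. In (1), we replace $z$ by $\pi_\#z$ and look for a filling with vertices in $Z$. In (2) and (3), we restrict to simplices with vertices in $Z$. Each problem then becomes a system of linear equations over $\Z$, which is solvable by the first part of the proof. As $X$ is doubling, the number of unknowns and of non-trivial equations is bounded in terms of $Q$. The coefficients and right-hand sides are bounded as well; for the equation $u[X]=1$ this follows from Lemma \ref{lem:fund}. So only finitely many systems occur, and they have uniformly bounded solutions. In (3) the bound does not involve $Q$. We return to the original problem by pulling back cochains with $\pi$ and, in (1) and (2), by correcting with the homotopy between the identity and $\pi_\#$ from Lemma \ref{lem:cone}. This changes the scales by a factor independent of $Q$.
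\end{proof}

\begin{lemma}\label{lem:refine}
For $r\le s$ there is a random chain map $\cR\colon C_*^s\to C_*^r$, with finitely many possible values, such that the following holds for each $j$-simplex $\sigma$. The vertices of $\cR\sigma$ lie within distance $Cs$ of $\sigma$, we always have $|\cR\sigma|\le C(s/r)^n$, and the expectation of $|\cR\sigma|$ is at most $C(s/r)^j$.
\end{lemma}

\begin{proof}
To each $j$-simplex $\sigma$ of diameter at most $s$ we assign an $(n-j)$-cochain $u_\sigma$, and we extend the assignment linearly. For a vertex we use Lemma \ref{lem:local}(3). For $j\ge1$ we use Lemma \ref{lem:local}(2) to solve $\delta u_\sigma=u_{\partial\sigma}$, where $u_\sigma=0$ if $j>n$. In the end, all $u_\sigma$ are defined at a common scale $t=s/C$, are bounded by $C$, and are supported within distance $Cs$ of $\sigma$.

Let $\pi$ be the random map of Lemma \ref{lem:round}(2) for the parameter $t'=t/C$. After decreasing $r$ by a bounded factor we may assume that $r\le t'$. If the constant in $t'$ is large enough, then $\pi^*u_\sigma$ is defined at scale $r$, and $u_x(\pi_\#[X]_r)=1$ for every vertex $x$. Order $X$ linearly and define
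$$\cR\sigma=\pm\,[X]_r\cap\pi^*u_\sigma,$$
using the simplicial cap product $[x_0,\dots,x_n]\cap u=u([x_0,\dots,x_p])\,[x_p,\dots,x_n]$. Since $[X]_r$ is a cycle, $\cR$ is a chain map for suitable signs depending only on $j$. By Lemma \ref{lem:fund} and Ahlfors regularity, at most $C(s/r)^n$ simplices of $[X]_r$ can contribute to $\cR\sigma$. Each contributes a bounded amount, and only if $\pi$ is injective on its front $(n-j)$-face. This has probability at most $C(r/s)^{n-j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mfd}]
Fix $0<\varepsilon\le1/5$. In this proof, the constants $C$ do not depend on $\varepsilon$. Let $z\in C_{j-1}^r$ be a cycle with $N=|z|\ge1$, and put $r_i=\varepsilon^{-i}r$ and $s_i=A^jr_i$. Lemma \ref{lem:round}(2), with parameter $r_{i+1}/5$, gives maps $\pi_i$ such that the cycles $z_0=z$ and $z_{i+1}=\pi_{i\#}z_i$ satisfy
$$z_i\in C_{j-1}^{r_i},\qquad|z_i|\le(C\varepsilon^{j-1})^iN .$$
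For small $\varepsilon$, let $l$ be the least integer with $(C\varepsilon^{j-1})^lN<1$. Then $z_l=0$. If $r$ is small in terms of $N$ and $\varepsilon$, all scales used below are admissible.

Choose independent random chain maps $\cR_{i+1}\colon C_*^{s_{i+1}}\to C_*^{r_i}$ as in Lemma \ref{lem:refine}. On the faces $\tau$ of $z_i$, we build a chain homotopy $h$ between the identity and $\cR_{i+1}\pi_{i\#}$ by filling the cycles $\tau-\cR_{i+1}\pi_{i\#}\tau-h\partial\tau$ with Lemma \ref{lem:local}(1). This takes $j$ steps, and in each step $Q$ depends only on $\varepsilon$. Thus $c_i=hz_i$ satisfies
$$\partial c_i=z_i-\cR_{i+1}z_{i+1},\qquad c_i\in C_j^{s_i},\qquad|c_i|\le C_\varepsilon|z_i| .$$
The boundary of $c=\sum_{i<l}\cR_1\cdots\cR_ic_i$ telescopes to $z$, and $c$ has mesh at most $A^jr$. Since $c_i$ is independent of $\cR_1,\dots,\cR_i$, the expectation of $|c|$ is at most
$$\sum_{i<l}(C\varepsilon^{-j})^i\,C_\varepsilon\,(C\varepsilon^{j-1})^iN\le C_\varepsilon'N^{1+\gamma},\qquad\gamma=\frac{\log(C^2/\varepsilon)}{\log(\varepsilon^{1-j}/C)}.$$
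Some outcome satisfies this bound, and $\gamma\to1/(j-1)$ as $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mfd}]
Combine Propositions \ref{prop:mfd} and \ref{prop:hur} with Lemma \ref{lem:system}. For the last assertion, $X$ is quasiconvex by \cite{Sem1}, and so \cite{LWY} applies to its length metric.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Semmes spaces}
We show that the hypothesis on loops in Theorem \ref{thm:mfd} is needed. The spaces are those of \cite{HW,PW,Sem2}, and the counting argument is a variant of one by Freedman and Skora \cite{FS}.

Let $V_0\supset V_1\supset\cdots$ be the unions of solid tori in $\mathbb S^3$ obtained by iterating either the Bing double or the Whitehead double. Each component of $V_i\setminus\operatorname{int}V_{i+1}$ is a copy of the exterior $E$ of the Borromean rings or of the Whitehead link, respectively. Both exteriors are hyperbolic. Hence their boundary tori are incompressible, and essential loops on different boundary tori are not freely homotopic in $E$.

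Let $Y$ be obtained from $\mathbb S^3$ by collapsing the components of $\bigcap V_i$ to points. Give $Y$ the length metric in which the pieces of level $i$ are copies of one Riemannian model scaled by $\lambda^i$. Then $Y$ is Ahlfors $3$-regular and linearly locally contractible if $\lambda<2^{-1/3}$ in the Bing case, and if $\lambda<1$ in the Whitehead case \cite{PW,Sem2}. The product $X$ of $Y$ with a flat $(n-3)$-torus is homeomorphic to $\mathbb S^3\times\mathbb T^{n-3}$, for $n\ge3$ in the Bing case and for $n\ge4$ in the Whitehead case \cite{Dav}.

\begin{proposition}
If $X$ is locally $\alpha$-H\"older $1$-connected, then $\alpha\le2\log_2(1/\lambda)$.
\end{proposition}

\begin{proof}
By projecting to $Y$, we find for large $l$ an $\alpha$-H\"older disk $u$ in the image of $V_0$ whose boundary is an essential loop on $\partial V_l$. Fix $k>l$. Perturb $u$ by much less than $\lambda^k$ so that it becomes smooth near, and transverse to, $\partial V_i$ for $l<i\le k+1$. Call a curve in $u^{-1}(\partial V_i)$ essential if its image is not contractible in $\partial V_i$. Call a component of $u^{-1}(V_i)$ essential if its outer boundary curve is essential and its inner boundary curves are not.

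The boundary loop of $u$ is not contractible in $V_0\setminus\operatorname{int}V_{l+1}$, so there is an essential curve of level $l+1$. Take an innermost one. By incompressibility, the region just inside it is mapped to $V_{l+1}$. It is therefore an essential component.

Now let $P$ be an essential component of level $i\le k$. The region of $P\setminus u^{-1}(V_{i+1})$ adjacent to the outer curve is mapped to a copy of $E$. By the two properties of $E$ above, at least two of its inner boundary curves are essential. These have level $i+1$. Taking inside each of them an innermost essential curve of level $i+1$ in $P$, we find two essential components of level $i+1$ in $P$.

So there are at least $2^{k-l-1}$ essential components of level $k$, and each contains a point mapped to $V_{k+1}$. The distance between $V_{k+1}$ and $\partial V_k$ is comparable to $\lambda^k$. Hence each of these components contains a disk of radius $\lambda^{k/\alpha}/C$. Comparing areas shows that $2^k\lambda^{2k/\alpha}$ stays bounded as $k\to\infty$.
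\end{proof}

In the Bing case with $2^{-1/2}<\lambda<2^{-1/3}$, the bound is less than one. By \cite{LWY}, this Ahlfors regular, linearly locally contractible $3$-sphere does not satisfy a quadratic isoperimetric inequality for Lipschitz curves. For $n\ge4$, the Whitehead case makes the bound arbitrarily small. Yet all these spaces have the filling exponents of Proposition \ref{prop:mfd}.

\subsection{Heisenberg groups}
Let $\mathbb H^n$ be the Heisenberg group of dimension $2n+1$ with its Carnot--Carath\'eodory metric.

\begin{corollary}
For $n\ge2$, the group $\mathbb H^n$ is $\beta$-H\"older $k$-connected for all $k$ and all $\beta<\frac{n+1}{n+2}$.
\end{corollary}

\begin{proof}
The group is Lipschitz $1$-connected \cite{WY1}. Young \cite{You1,You2} proved that, in a left-invariant Riemannian metric, Lipschitz $(j-1)$-cycles of mass at most $V$, $V\ge1$, have fillings of mass at most $CV^{\nu_j}$. Here one can take $\nu_{n+1}=(n+2)/n$, and $\nu_j=j/(j-1)$ for all other $j$.

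These numbers are filling exponents. Indeed, by dilation it suffices to consider cycles of mesh at most one. Move the vertices to those of a lattice-invariant triangulation, and replace each simplex inductively by a simplicial chain. Only finitely many configurations occur up to translation, so the number of simplices grows by a bounded factor. Fill the resulting cycle simplicially, using Young's estimate and the deformation theorem, and connect it to the original cycle by Lemma \ref{lem:cone}.

In Proposition \ref{prop:hur} we thus have $\delta_j=j$ for $j\le n$, and $\delta_j=j(n+2)/(n+1)$ for $j>n$.
\end{proof}

The bound is optimal for $k\ge n$. For $\beta>\frac{n+1}{n+2}$ there are $\beta$-H\"older maps $\mathbb S^n\to\mathbb H^n$ that have no $\beta$-H\"older extension to the ball \cite{HMS}.

\end{document}
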